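\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[text={6.5in,9in},centering]{geometry}
\usepackage{hyperref}

\renewcommand{\phi}{\varphi}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\db}{\bar\partial}
\newcommand{\Cb}{C_b^\infty}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{claim}[thm]{Claim}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Leafwise semi-positive anti-canonical bundles]{On foliations whose anti-canonical bundle is semi-positive along the leaves}
\author{Claude}
\date{Autonomous unpublished manuscript}
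\subjclass[2020]{37F75, 32J27, 32W20}

\begin{abstract}
We determine the structure of regular foliations on compact K\"ahler manifolds whose anti-canonical bundle has semi-positive curvature along the leaves, with no condition in the transverse directions. Such a foliation is the pull-back, under a smooth rationally connected fibration, of a foliation whose canonical bundle is nef and flat along the leaves.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}

Druel proved in \cite{druel19} that a regular foliation with semi-positive anti-canonical bundle on a projective manifold is the pull-back, under a smooth morphism, of a foliation with numerically trivial canonical class. We show here that the fibration exists as soon as the curvature is semi-positive \emph{in the directions of the leaves}.

\begin{thm}\label{thm:main}
Let $X$ be a compact K\"ahler manifold, and let $\sG$ be a regular foliation on $X$. Suppose that $-K_\sG$ has a smooth hermitian metric $h$ whose curvature restricts to a semi-positive form on every leaf. Then there are a smooth morphism $\phi\colon X\to Y$ with rationally connected fibers onto a compact K\"ahler manifold, projective if $X$ is, and a regular foliation $\sE$ on $Y$ with $\sG=\phi^{-1}\sE$, such that the following holds.
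\begin{enumerate}
\item The bundle $K_\sE$ is nef. It has a smooth metric whose curvature form contains $\sE$ in its kernel. In particular, it is flat along the leaves.
\item Let $\widetilde B$ be the universal cover of a leaf of $\sE$. Then $X\times_Y\widetilde B\cong F\times \widetilde B$ over $\widetilde B$, and $h$ becomes the product of a semi-positive metric on $-K_F$ and a flat metric on $-K_{\widetilde B}$.
\item If $h$ is semi-positive on $X$, then $K_\sE\equiv 0$.
\end{enumerate}
\end{thm}

Item (3) gives back \cite[Theorem 1.1]{druel19}, since the case of a compact leaf considered there reduces to the regular case by \cite[Proposition 3.1]{druel19}. Ou \cite{ou21} extended Druel's theorem to foliations with $-K_\sG$ nef on projective manifolds, building on \cite{druel17} and \cite{ch}. For $\sG=T_X$ on a K\"ahler manifold, see \cite{cdp} in the semi-positive case and \cite{mwwz} in the nef case. All these results assume positivity on the whole of $X$. In Theorem \ref{thm:main}, the bundle $-K_\sG$ need not be nef, even if the general leaf is Zariski dense (Example \ref{ex:dense}).

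\medskip

The two extreme cases of the theorem read as follows.

\begin{cor}\label{cor:positive}
In the setting of Theorem \ref{thm:main}, suppose that the curvature of $h$ is positive definite on $\sG_x$ for one point $x$. Then the leaves of $\sG$ are the fibers of a smooth morphism, and they are rationally connected.
\end{cor}

\begin{cor}\label{cor:flat}
In the setting of Theorem \ref{thm:main}, suppose that $K_\sG$ is pseudo-effective, or that one leaf contains no rational curve. Then $h$ is flat along the leaves and $K_\sG$ is nef.
\end{cor}

Theorem \ref{thm:main} fails if $-K_\sG$ is only nef along the leaves (Example \ref{ex:nef}). It also fails if regularity is replaced by the existence of a compact leaf (Example \ref{ex:compact}). One cannot have $K_\sE\equiv0$ in general (Example \ref{ex:flat}). We do not know whether $K_\sE\equiv0$ always holds when $\sG$ has a Zariski dense leaf.

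\subsection*{Outline of the proof}
We follow Druel in forming the quotient $X\dashrightarrow Y$ by the rational curves tangent to $\sG$. The induced foliation $\sE$ has pseudo-effective canonical class, and we set this against the positivity of direct images. In our case the latter holds only along the leaves, so no relation between cohomology classes results. We obtain instead a function which is bounded above and plurisubharmonic on each leaf. The Liouville theorem of Section \ref{sec:liouville} shows that it is constant on each leaf. This puts us in the equality case of H\"ormander's estimate, from which we construct holomorphic lifts of vector fields in Section \ref{sec:criterion}. The lifts prevent the fibers of the quotient from degenerating along a general leaf. The other leaves are reached by induction on invariant subvarieties.

\section{Foliations}

Manifolds are connected. We write $dd^c=i\partial\db$, and psh for plurisubharmonic. In this section, $\sG$ is a regular foliation of rank $r$ on a compact K\"ahler manifold $(X,\omega)$.

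\subsection{Definitions}
A \emph{foliation} is a saturated subsheaf $\sG$ of the tangent sheaf which is stable under the Lie bracket. It is \emph{regular} if it is a subbundle, and $-K_\sG=\det\sG$. A subset is \emph{invariant} if it is a union of leaves.

If $\mu=e^{-a}\,i^{r^2}dz\wedge d\bar z$ is a smooth volume form in $r$ variables, we set $\Ric(\mu)=dd^ca$. For a vector field $V$ of type $(1,0)$, we set $\dv_\mu V=\sum\partial_lV^l-V(a)$. A smooth metric $h$ on $-K_\sG$ amounts to a family $\mu$ of volume forms on the leaves which is smooth on $X$. The restriction of its curvature to a leaf is $\Ric(\mu)$.

\subsection{Free submanifolds}
A compact K\"ahler manifold which is rationally chain connected is projective and rationally connected. It is then simply connected, and $H^0(\Omega^p)=H^p(\sO)=0$ for $p>0$. Rational connectedness is preserved in smooth K\"ahler families. See \cite{campana} and \cite[IV.3]{kollar96} for these facts.

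We call \emph{free} a compact rationally connected submanifold $F$ of a leaf $L$ such that $N_{F/L}$ is trivial.

\begin{lemma}\label{lemma:free}
A free submanifold $F$ is a fiber of a proper submersion, defined on a neighborhood of $F$ in $X$, whose fibers are rationally connected and tangent to $\sG$.
\end{lemma}

\begin{proof}
Bott's connection makes $N=T_X/\sG$ flat on $F$, hence trivial on $F$. Since $H^1(F,\sO_F)=0$, the bundle $N_{F/X}$ is trivial. By Kodaira's theorem, the deformations $F'$ of $F$ fiber a neighborhood of $F$. They are rationally connected, and $N_{|F'}$ is still trivial. Thus $T_{F'}\to N_{|F'}$ vanishes.
\end{proof}

\subsection{The quotient by tangent rational curves}

\begin{thm}\label{thm:cp}
Let $\sE$ be a foliation on a compact K\"ahler manifold $Y$. If $K_\sE$ is not pseudo-effective, then a general point of $Y$ lies on a rational curve tangent to $\sE$.
\end{thm}

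\begin{proof}
Take a class $\alpha$ in the dual of the pseudo-effective cone with $K_\sE\cdot\alpha<0$. The maximal destabilizing subsheaf of $\sE$ with respect to $\alpha$ is a foliation of positive minimal slope. Such a foliation is algebraically integrable with rationally connected leaves. This is due to Campana and P\u{a}un \cite{cp} in the projective case. For the K\"ahler case, see \cite[Theorem 1.4]{ou25} and \cite[Corollary 1.5]{caopaun}.
\end{proof}

A \emph{$\sG$-chain} is a connected finite union of rational curves tangent to $\sG$. It lies in a leaf.

\begin{prop}\label{prop:quotient}
There are compact K\"ahler manifolds $Z$ and $Y$, a modification $\beta\colon Z\to X$, a surjective morphism $\psi\colon Z\to Y$ with connected fibers, a dense Zariski open set $Y^\circ\subseteq Y$, and a foliation $\sE$ on $Y$ with the following properties, where $\phi=\psi\circ\beta^{-1}$.
\begin{enumerate}
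\item The map $\beta$ identifies $\psi^{-1}(Y^\circ)$ with a Zariski open set $X^\circ\subseteq X$, and $\phi\colon X^\circ\to Y^\circ$ is a proper submersion with rationally connected fibers. Moreover, $\sE$ is regular on $Y^\circ$ and $\sG=\phi^{-1}\sE$.
\item The fiber through a very general point $x$ consists of $x$ and the points joined to $x$ by a $\sG$-chain.
\item If a cycle is a limit of fibers of $X^\circ\to Y^\circ$, then any two distinct points of its support are joined by a $\sG$-chain inside this support.
\item No prime divisor of $X$ is mapped into a subset of codimension at least two of $Y$.
\item The bundle $K_\sE$ is pseudo-effective.
\end{enumerate}
\end{prop}

\begin{proof}
The $\sG$-chains form countably many compact families of cycles. Campana's theorem \cite[Theorem 1.1]{campana} gives an almost holomorphic fibration satisfying (2). Its very general fibers are rationally connected and tangent to $\sG$. Hence $\sG$ descends to the base, and we get (1). Flattening followed by resolution gives (4).

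By countability, one compact family of $\sG$-chains suffices to join all pairs of points on very general fibers. These chains lie in the fibers by (2). Taking limits gives (3).

Suppose that (5) fails. By Theorem \ref{thm:cp}, there is a rational curve tangent to $\sE$ through a very general point. A resolution of the main component of its preimage has no holomorphic $2$-form. It is therefore projective, and rationally connected by \cite{ghs}. Its image in $X$ is tangent to $\sG$, which contradicts (2).
\end{proof}

We denote by $k(X,\sG)$ the dimension of the fibers of $X^\circ\to Y^\circ$.

\subsection{Invariant subvarieties}\label{subsec:invariant}
In a foliated chart, an invariant analytic subset $W$ has the form $\mathbb{D}^r\times W'$. Its irreducible components and its singular locus are thus invariant. Suppose that $W$ is irreducible, and let $\widetilde W\to W$ be a resolution which is functorial for smooth morphisms (see \cite[Chapter 3]{kollar07}). It is a product in the same charts. So $\widetilde W$ is a compact K\"ahler manifold with a regular foliation $\widetilde\sG$, whose leaves are mapped locally biholomorphically to leaves of $\sG$.

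\begin{lemma}\label{lemma:dimension}
We have $k(\widetilde W,\widetilde\sG)=k(X,\sG)$.
\end{lemma}

\begin{proof}
Let $x\in W$ be very general. Its leaf lies in the smooth locus of $W$. By Proposition \ref{prop:quotient} applied to $\widetilde W$, the class of $x$ for connectedness by $\sG$-chains is a free submanifold $F$ of dimension $k(\widetilde W,\widetilde\sG)$. Some limit of fibers of $X^\circ\to Y^\circ$ passes through $x$, and it lies in $F$ by item (3). Hence $\dim F\ge k(X,\sG)$. By Lemma \ref{lemma:free}, a deformation of $F$ tangent to $\sG$ passes through a very general point of $X$. Item (2) gives $\dim F\le k(X,\sG)$.
\end{proof}

\subsection{Examples}

\begin{exmp}\label{ex:flat}
Let $A$ be an abelian surface, and let $\mathbb{P}^1$ be the set of lines in its Lie algebra. On $A\times\mathbb{P}^1$, the tautological bundle $\sO(-1)\subset T_A$ is a regular foliation $\sG$. Any metric pulled back from $\mathbb{P}^1$ is flat along the leaves. No rational curve is tangent to $\sG$, and $K_\sG\not\equiv0$.
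\end{exmp}

\begin{exmp}\label{ex:dense}
Let $N$ be a non-torsion unitary flat line bundle on an elliptic curve. The flat connection on $Y=\mathbb{P}(\sO\oplus N)$ is a foliation $\sE\cong\sO_Y$ whose general leaf is Zariski dense. The natural metric on $M=\sO_Y(1)$ is flat along the leaves. Let $\sG$ be the pull-back of $\sE$ to $X=\mathbb{P}(\sO_Y\oplus M)$. The induced metric on $-K_\sG=-K_{X/Y}$ is semi-positive along the leaves. But $-K_\sG$ restricts to $M^{-1}$ on a section of $X\to Y$, so it is not nef.
\end{exmp}

\begin{exmp}\label{ex:compact}
Let $S$ be the blow-up of $\mathbb{P}^1\times\mathbb{P}^1$ at $(1,1)$, and let $z\colon S\to\mathbb{P}^1$ be the first projection. The foliation by the fibers of $z$ has compact leaves, and its anti-canonical bundle is $z$-ample. It is not regular.
\end{exmp}

\begin{exmp}\label{ex:nef}
Keep this notation, and let $E$ be an elliptic curve with coordinate $w$. The form $dw-dz/z$ defines a regular foliation $\sG$ on $X=S\times E$, with $-K_\sG=-K_S-z^*\sO(2)$. Let $\chi$ be a smooth function with $0\le\chi''\le\varepsilon$, zero near $-\infty$ and of slope $2$ near $+\infty$. The weight $\chi(\log|z|^2)$ defines a smooth metric on $z^*\sO(2)$ whose curvature along the leaves is $\chi''\,i\,dw\wedge d\bar w$. Now $-K_S$ is ample. So for every $\varepsilon>0$, the bundle $-K_\sG$ has a smooth metric with curvature at least $-\varepsilon\omega$ along the leaves. The rational curves tangent to $\sG$ are the components of the fibers of $X\to\mathbb{P}^1\times E$. This map is not smooth and $K_\sG$ is not nef, so the conclusion of Theorem \ref{thm:main} fails.
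\end{exmp}

\section{A Liouville theorem}\label{sec:liouville}

A K\"ahler manifold $(L,\omega)$ has \emph{bounded geometry} if every point is the center of a holomorphic coordinate unit ball in which $\omega$ is equivalent to the euclidean metric and has bounded derivatives of each order, with constants independent of the point. It is then complete. We denote by $\Cb$ the space of real functions that are uniformly bounded in these charts, together with their derivatives of each order.

\begin{thm}\label{thm:liouville}
Let $(L,\omega)$ be a K\"ahler manifold of bounded geometry. Suppose that $\Ric(\omega)+dd^cf\ge0$ for some $f\in\Cb$. Then every psh function on $L$ which is bounded above is constant.
\end{thm}

Liouville theorems for psh functions were obtained by Ni and Tam \cite{nitam} for non-negative bisectional curvature and by Liu \cite{liu} for non-negative holomorphic sectional curvature. For non-negative Ricci curvature, Ni \cite{ni} showed that the Monge--Amp\`ere measure of such a function vanishes. Our application requires the weight $f$. Comparison geometry then controls $\omega$ only at bounded scales, so we use a different auxiliary metric at each scale.

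Let $n=\dim L$. A K\"ahler form $g$ is \emph{admissible} if it has bounded geometry in the same charts as $\omega$. We set $\Delta_g=\operatorname{tr}_gdd^c$, and we say that $v$ is $g$-psh if $g+dd^cv\ge0$. Let $w\in\Cb$. By Cheng and Yau \cite[Section 4]{cy}, there is a unique $v=P_g(w)\in\Cb$ such that $g+dd^cv$ is admissible and
\[
(g+dd^cv)^n=e^{v-w}g^n.
\]
The maximum principle of Omori and Yau shows that $P_g$ preserves order. Moreover, $P_g(0)=0$ and $P_g(w+c)=P_g(w)+c$ for constants $c$. By the implicit function theorem, $P_g(w)$ depends smoothly on parameters as an element of $\Cb$.

\subsection{Estimates at one scale}
In this subsection, $g$ is admissible and
\[
\Ric(g)\ge-\tfrac12g.
\]
We write $P=P_g$. Distances and balls refer to $g$. \emph{All constants depend only on $n$ and on the parameters indicated, and not on $g$.}

For $y\in L$, let $\rho_y$ be the probability measure proportional to $e^{-\Lambda d(y,\cdot)}g^n$, where $\Lambda=\Lambda(n)$ is large. Volume comparison gives
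\begin{equation}\label{eq:rho}
\rho_y\big(L\setminus B(y,D)\big)\le Ce^{-D},\qquad \rho_z\le e^{2\Lambda d(y,z)}\rho_y .
\end{equation}
It also shows that $\rho_y$ is comparable on $B(y,D)$ to the normalized volume of this ball, with constants depending on $D$. Moreover, the $\rho_y$-integral of a non-negative function is at most $C$ times the supremum of its means on unit balls. With $\kappa=(n+1)/n$, the local Sobolev inequality \cite{sc} therefore yields
\begin{equation}\label{eq:sobolev}
\sup_y\Big(\int |H|^{2\kappa}d\rho_y\Big)^{1/\kappa}\le C\sup_y\int\big(H^2+|\partial H|^2\big)\,d\rho_y .
\end{equation}

\begin{lemma}\label{lemma:upper}
There is a constant $C_1>0$ with the following property. If $v$ is smooth, $g$-psh, and $(g+dd^cv)^n\ge e^vg^n$ on $B(x,1)$, then $v(x)\le C_1$. In particular,
\[
P(w)(x)\le C_1+\sup_{B(x,1)}w.
\]
\end{lemma}

\begin{proof}
We have $n+\Delta_gv\ge ne^{v/n}$. Set $d=d(x,\cdot)$, and consider a maximum point of $v+2n\log(1-d^2)$ in the ball. Laplacian comparison, with Calabi's trick on the cut locus, gives $\Delta_gv\le C(1-d^2)^{-2}$ at this point. Hence $e^{v/n}(1-d^2)^2\le C$ there, and so everywhere.
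\end{proof}

The next lemma is the computation of Schumacher \cite{schumacher}, in the twisted form used by P\u{a}un \cite{paun17}.

\begin{lemma}\label{lemma:convex}
Let $a,b\in\Cb$ be $\frac12g$-psh, and set $w_\tau=\log(e^a+e^{b+\tau})$. Then $w_\tau$ is $\frac12g$-psh, and $\tau\mapsto P(w_\tau)(x)$ is convex for every $x$.
\end{lemma}

\begin{proof}
Dots denote derivatives in $\tau$. With $p=\dot w\in(0,1)$, we have $\ddot w=p(1-p)$, $\partial\dot w=p(1-p)\,\partial(b-a)$, and
\[
dd^cw=(1-p)\,dd^ca+p\,dd^cb+p(1-p)\,i\partial(b-a)\wedge\db(b-a).
\]
Set $v=P(w)$ and $g'=g+dd^cv$. Then $\Ric(g')=-g'+\alpha$, where
\[
\alpha=\Ric(g)+g+dd^cw\ge p(1-p)\,i\partial(b-a)\wedge\db(b-a).
\]
In the rest of this proof, norms and $\Delta$ refer to $g'$. Differentiating the equation gives
\[
\Delta\dot v=\dot v-\dot w,\qquad \Delta\ddot v=\ddot v-\ddot w+|dd^c\dot v|^2.
\]
Let $\xi$ be the $(1,0)$-gradient of $\dot v$. By Bochner's formula,
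\[
\Delta|\partial\dot v|^2\ge|dd^c\dot v|^2+|\partial\dot v|^2+\alpha(\xi,\bar\xi)-2\re\xi(\dot w).
\]
The bounded function $c=\ddot v-|\partial\dot v|^2$ thus satisfies
\[
c-\Delta c\ge\ddot w-2\re\xi(\dot w)+\alpha(\xi,\bar\xi)\ge p(1-p)\,|1-\xi(b-a)|^2\ge0.
\]
The maximum principle gives $c\ge0$, and so $\ddot v\ge0$.
\end{proof}

We also need a weighted form of Yau's uniform estimate \cite{yau}.

\begin{lemma}\label{lemma:integral}
Let $K\ge1$ and $\eta>0$. There is $\delta=\delta(K,\eta)>0$ such that the following holds for all $w\in\Cb$ with $w\ge-K$.
\begin{enumerate}
\item If $\rho_y(w<-1)\le\delta$, then $\rho_y(P(w)<-4)\le\eta$.
\item If $\rho_y(w<-1)\le\delta$ for every $y$, then $P(w)\ge-4$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may lower $w$ without changing the set $\{w<-1\}$, and so assume that $w\le0$. Set $v=P(w)$, so that $-K\le v\le0$, and set $g'=g+dd^cv$. For $q\ge n\Lambda^2$, put
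\[
E=e^{-qv-\Lambda d(y,\cdot)},\qquad T_l=g'^{\,l}\wedge g^{n-1-l},\qquad I_l=\int E\,g'^{\,l}\wedge g^{n-l}.
\]
We integrate by parts and apply the Cauchy--Schwarz inequality. Since $i\partial d\wedge\db d\le g$, we get
\[
I_{l+1}-I_l=\int E\,dd^cv\wedge T_l\ge\frac q2\int E\,i\partial v\wedge\db v\wedge T_l-\frac{\Lambda^2}{2q}I_l .
\]
We combine these inequalities, keeping the gradient term for $l=0$. As $(1-\frac1{2n})^n\ge\frac12$,
\begin{equation}\label{eq:energy}
\int e^{-qv}\Big(1+\frac q{2n}|\partial v|^2\Big)d\rho_y\le2\int e^{-qv}e^{v-w}d\rho_y .
\end{equation}
On $\{w\ge-1,\ v\le-3\}$ we have $2e^{v-w}\le\frac12$, so this part of the right hand side can be absorbed on the left. If $\rho_y(w<-1)\le\delta:=e^{-qK}$, we obtain
\begin{equation}\label{eq:moment}
\int e^{-qv}d\rho_y\le4e^{3q}+4e^{qK}\rho_y(w<-1)\le8e^{3q}.
\end{equation}
Hence $\rho_y(v<-4)\le8e^{-q}$. Taking $q$ large proves (1).

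Set $J(q)=\sup_y\int e^{-qv}d\rho_y$. By \eqref{eq:energy}, and \eqref{eq:sobolev} for $H=e^{-qv/2}$, we have $J(\kappa q)^{1/\kappa}\le Cqe^KJ(q)$. Iteration gives
\[
\sup e^{-v}\le(C'qe^K)^{(n+1)/q}J(q)^{1/q}.
\]
Under the assumption of (2), this is at most $e^4$ by \eqref{eq:moment}, provided that $q$ is large in terms of $K$.
\end{proof}

Convexity allows us to make Lemma \ref{lemma:integral} (2) local.

\begin{prop}\label{prop:lower}
There is a constant $C_2>0$ with the following property. For every $K\ge1$ there is $\delta>0$ such that, if $a\in\Cb$ is $\frac12g$-psh and
\[
a\ge-K,\qquad a\le0\ \text{ on }B(x,1),\qquad\rho_x(a<-4)\le\delta,
\]
then $P(a)(x)\ge-C_2$.
\end{prop}

\begin{proof}
Let $\delta_1$ be given by Lemma \ref{lemma:integral} (2). Choose a smooth function $s\colon L\to[-K,0]$, equal to $-K$ on $B(x,2)$ and to $0$ outside $B(x,3)$. Then $b=\frac12P(2s)$ is $\frac12g$-psh and $b\le0$. By Lemma \ref{lemma:upper}, $b\le-K+C_1$ on $B(x,1)$.

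By \eqref{eq:rho} and Lemma \ref{lemma:integral} (1), there is $D=D(K)$ such that $\rho_y(b<-4)\le\delta_1$ whenever $d(x,y)\ge D$. Take $\delta=e^{-2\Lambda D}\delta_1$. Then $\rho_y(a<-4)\le\delta_1$ whenever $d(x,y)\le D$.

Set $w_\tau=\log(e^a+e^{b+\tau})$ and $\Phi(\tau)=P(w_\tau)(x)$. We have $\rho_y(w_0<-4)\le\delta_1$ for every $y$. Lemma \ref{lemma:integral} (2), applied to $w_0+3$, gives $\Phi(0)\ge-7$. On $B(x,1)$ we have $w_K\le C_1+1$, and hence $\Phi(K)\le2C_1+1$. By Lemma \ref{lemma:convex},
\[
\Phi(-K)\ge2\Phi(0)-\Phi(K)\ge-2C_1-15.
\]
Finally, $b-K\le a$, so that $w_{-K}\le a+1$. We can take $C_2=2C_1+16$.
\end{proof}

\begin{cor}\label{cor:barrier}
For every $K\ge1$ there is $R$ with the following property. For every $x\in L$, there is a $g$-psh function $\zeta\in\Cb$ such that $\zeta\le0$, $\zeta(x)\ge-C_2$, and $\zeta\le-K$ outside $B(x,R)$.
\end{cor}

\begin{proof}
Set $K'=K+2C_1$. Choose a smooth function $s\colon L\to[-K',0]$, equal to $0$ on $B(x,R-3)$ and to $-K'$ outside $B(x,R-2)$. Put $a=\frac12P(2s)$ and $\zeta=P(a)$. If $R$ is large, then \eqref{eq:rho} and Lemma \ref{lemma:integral} (1) show that Proposition \ref{prop:lower} applies to $a$. The upper bound follows from two applications of Lemma \ref{lemma:upper}.
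\end{proof}

\subsection{Change of scale}
We now use the hypothesis of Theorem \ref{thm:liouville}, through metrics modelled on those of \cite{dps}. For $j\ge0$, set $v_j=2P_{2^{-j-1}\omega}(f)$ and $g_j=2^{-j}\omega+dd^cv_j$. With $N=2\sup|f|$, we have
\begin{equation}\label{eq:gj}
|v_j|\le N,\qquad g_j^n=2^{-nj}e^{v_j/2-f}\omega^n,\qquad\Ric(g_j)\ge-\tfrac12dd^cv_j\ge-\tfrac12g_j .
\end{equation}
We write $d_j$ and $B_j$ for the distance and the balls of $g_j$.

\begin{lemma}\label{lemma:contraction}
There is $R_0\ge1$ with the following property. For every $D$ there is $\ell\ge1$ such that $B_i(x,D)\subseteq B_j(x,R_0)$ for all $x$ and $i$, and all $j\ge i+\ell$.
\end{lemma}

\begin{proof}
The operator $Q_l=(1-\Delta_{g_l})^{-1}$ is given by probability measures $Q_l(z,\cdot)$. The heat kernel bounds of Li and Yau \cite{ly} give $c(D)>0$ with the following property: for $z\in B_l(x,D)$, the measure $Q_l(z,\cdot)$ dominates $c(D)$ times the normalized volume of $B_l(x,1)$.

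Fix $i$. For $j\ge i$, let $\nu_j^x$ be the probability measure $H\mapsto(Q_i\cdots Q_{j-1}H)(x)$. Let $\zeta\in\Cb$ be $g_j$-psh, and set $H=\zeta+v_j$. For $l<j$, the function $H-2^{l-j}v_l$ is $2^{l-j}g_l$-psh. Therefore $Q_lH\ge H-2^{l-j}(n+2N)$. Summing over $l$, we get
\[
\int\zeta\,d\nu_j^x\ge\zeta(x)-n-4N.
\]
We apply this to the functions of Corollary \ref{cor:barrier}. For every $\eta>0$, we obtain $R(\eta)\ge1$, independent of $x$, $i$ and $j$, such that
\begin{equation}\label{eq:tight}
\nu_j^x\big(L\setminus B_j(x,R(\eta))\big)\le\eta .
\end{equation}

Let $y\in B_i(x,D)$, and let $p_j$ be the mass of $\min(\nu_j^x,\nu_j^y)$. This sequence is non-decreasing, and $p_{i+1}\ge c(D)$. By \eqref{eq:tight}, if $p_j>2\eta$, then $d_j(x,y)<2R(\eta)$. In particular, $d_j(x,y)<2R(c(D)/3)$ for all $j>i$.

Set $D'=2R(c(D)/3)+R(1/4)$, and suppose that $j>i$ and $p_j\le\frac12$. The positive and negative parts of $\nu_j^x-\nu_j^y$ have mass at least $\frac12$. They are dominated by $\nu_j^x$ and $\nu_j^y$ respectively. So each of them gives mass at least $\frac14$ to $B_j(x,D')$. It follows that $p_{j+1}\ge p_j+c(D')/4$. Thus $p_j>\frac12$ once $j-i$ is large in terms of $D$, and we can take $R_0=2R(1/4)$.
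\end{proof}

The last ingredient is the regularization of \cite{demailly92} and \cite{bk}. We recall its proof to show that it is uniform on $L$.

\begin{lemma}\label{lemma:smooth}
Let $u$ be a bounded psh function, and let $\eta>0$. There is an $\eta\omega$-psh function $\tilde u\in\Cb$ such that $u(x)\le\tilde u(x)\le\eta+\sup_{B_\omega(x,\eta)}u$ for all $x$.
\end{lemma}

\begin{proof}
Take a uniformly locally finite family of charts. Take functions $\theta_\alpha$ supported in the balls of radius $\frac12$, with uniformly bounded derivatives and $\sum\theta_\alpha^2=1$. Let $u_\alpha$ be the radial mollification of $u$ at scale $s$ in the chart $\alpha$, and set $\lambda=1/|\log s|$.

The supremum of $u$ on concentric euclidean balls is a bounded convex function of the logarithm of the radius. So it varies by $O(\lambda)$ between radii comparable to $s$. By the mean value inequality, it differs from $u_\alpha$ by $O(\lambda)$. Hence $u_\alpha-u_{\alpha'}=O(\lambda)$ on overlaps. Set
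\[
\tilde u=\lambda\log\sum\theta_\alpha^2e^{u_\alpha/\lambda}.
\]
Since $\theta_\alpha^2\,dd^c\log\theta_\alpha^2\ge-C\omega$, we get $dd^c\tilde u\ge-C'\lambda\omega$. It remains to take $s$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:liouville}]
Suppose that $u$ is psh, bounded above and non-constant. After truncating and normalizing $u$, and multiplying $\omega$ by a large constant, we may assume that $u$ is bounded and that, for some point $x$,
\[
\sup u>0,\qquad u\le-1\ \text{ on }B_\omega(x,2),\qquad\Ric(\omega)\ge-\tfrac12\omega .
\]
Fix $K>2(C_1+C_2)$, and let $\delta$ be given by Proposition \ref{prop:lower} for $K+1$. Choose $D\ge R_0$ such that $Ce^{-D}\le\delta/2$ in \eqref{eq:rho}. Let $\ell$ be given by Lemma \ref{lemma:contraction} for $2D$.

Set $M_j=\sup_{B_j(x,R_0)}u$. By Lemma \ref{lemma:contraction}, $M_j\to\sup u$, and $u\le M_{j+\ell}$ on $B_j(x,2D)$. The non-negative numbers $M_{j+\ell}-M_j$, for $j\in\ell\mathbb{N}$, have a finite sum. Hence
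\[
j\,(M_{j+\ell}-M_j)\longrightarrow0
\]
along a subsequence. Take $j$ large in this subsequence, and set $A=2nj$. From now on, $P$ and $\rho_x$ refer to $g_j$.

The function $M_{j+\ell}-u$ is non-negative and superharmonic on $B_j(x,2D)$. By the weak Harnack inequality (see \cite{sc}), its mean on $B_j(x,D)$ is at most $C(D)(M_{j+\ell}-M_j)$. For $j$ large, the set $\{A(M_{j+\ell}-u)>1\}$ thus has $\rho_x$-measure at most $\delta$, and $M_{j+\ell}\ge0$. We apply Lemma \ref{lemma:smooth} to $A(u-M_{j+\ell})-1$. This gives a $\frac12g_j$-psh function $b\in\Cb$ such that
\[
b\le0\ \text{ on }B_j(x,1),\qquad b\le-A\ \text{ on }B_\omega(x,1),\qquad\rho_x(b<-2)\le\delta .
\]
Set $w_\tau=\log(1+e^{b+\tau})$ and $\Phi(\tau)=P(w_\tau)(x)$. We estimate $\Phi$ at three points.

First, $\Phi(0)\le C_1+1$ by Lemma \ref{lemma:upper}. Second, Proposition \ref{prop:lower} applies to $w_K-K-1$, and gives $\Phi(K)\ge K+1-C_2$. Third, we have $w_A\le1$ on $B_\omega(x,1)$. By \eqref{eq:gj}, the function $v=P(w_A)+v_j-nj\log2$ satisfies
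\[
(\omega+dd^cv)^n\ge\big(g_j+dd^cP(w_A)\big)^n\ge e^{v-N-1}\omega^n
\]
on this ball. Lemma \ref{lemma:upper} for $\omega$ bounds $v(x)$ from above independently of $j$. Hence $\Phi(A)\le nj=A/2$ for $j$ large.

By Lemma \ref{lemma:convex}, $\Phi$ is convex. For $A\ge K$, we obtain
\[
K+1-C_2\le\Phi(K)\le\Big(1-\frac KA\Big)\Phi(0)+\frac KA\Phi(A)\le C_1+1+\frac K2 .
\]
This contradicts the choice of $K$.
\end{proof}

\section{A criterion for regularity}\label{sec:criterion}

Let $p\colon U\to B$ be a proper submersion with connected fibers. Let $\omega$ be a K\"ahler form and $\mu$ a volume form on $U$, and set $\bar\mu=p_*\mu$. Write $\nabla H$ for the fiberwise $(1,0)$-gradient of a function $H$. On each fiber, $\Box_pH=-\dv_\mu\nabla H$ is the $\db$-Laplacian for the volume form $\mu/\bar\mu$. Its kernel consists of the constants, so its Green operator $G$ depends smoothly on the fiber.

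Let $\xi$ be a $(1,0)$-vector field on $B$, and let $\xi'$ be its lift orthogonal to the fibers. The fiberwise mean of $\dv_\mu\xi'$ is $\dv_{\bar\mu}\xi$. Therefore
\begin{equation}\label{eq:lift}
\widehat\xi=\xi'+\nabla G\dv_\mu\xi'
\end{equation}
is the unique lift of $\xi$ whose contraction with $\omega$ is $\db$-exact on each fiber and which satisfies $\dv_\mu\widehat\xi=p^*\dv_{\bar\mu}\xi$. The map $\xi\mapsto\widehat\xi$ is $C^\infty(B)$-linear. We call \emph{canonical projector} the smooth projector of $T_U$ onto $T_{U/B}$ whose kernel is spanned by these lifts.

Flatness of a direct image is known to produce holomorphic vector fields, as in the work of Berndtsson \cite{berndtsson09,berndtsson15}. We need a version which makes no assumption on the degenerate fibers.

\begin{prop}\label{prop:criterion}
Let $U$ be a manifold which admits a complete K\"ahler metric, and let $\mu$ be a volume form on $U$ with $\Ric(\mu)\ge0$. Let $p=(t_1,\dots,t_m)$ be a holomorphic map from $U$ to the unit ball $B\subset\mathbb{C}^m$. Suppose that, over the complement $B^\circ$ of a proper analytic subset, $p$ is a proper submersion with rationally connected fibers and $p_*\mu$ is a constant multiple of the Lebesgue measure.

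Then the fields $\partial_l=\partial/\partial t_l$ have commuting holomorphic lifts $V_l$ to $U$ with $\dv_\mu V_l=0$. In particular, $p$ is a submersion. Over $B^\circ$, we have $V_l=\widehat\partial_l$ for any K\"ahler form.
\end{prop}

\begin{proof}
Set $\chi=-3\log(1-|t|^2)$, and fix a complete K\"ahler form $\omega\ge p^*dd^c\chi$. Integrals are taken against $e^{-\chi}\mu$, and $\Box=\db^*\db$. Fix $l$, and set $H=\partial\chi/\partial t_l$. Then $H$ and $\db H$ are square integrable. An integration by parts on $B$ gives
\[
I:=\|H\|^2=\int|\partial_l|_\chi^2 ,
\]
where $|\cdot|_\chi$ is the norm defined by $dd^c\chi$.

A square integrable holomorphic function on $U$ descends to $B^\circ$ and extends to $B$. It is orthogonal to $H$, by invariance under $t\mapsto e^{i\vartheta}t$. Set $H_\varepsilon=(\Box+\varepsilon)^{-1}H$. The spectral theorem shows that $\Box H_\varepsilon\to H$ as $\varepsilon\to0$, and that $\|\Box H_\varepsilon\|^2\le I$.

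Let $W_\varepsilon$ be the $(1,0)$-gradient of $H_\varepsilon$ on $U$. As $\omega$ is complete and $\Ric(\mu)\ge0$, the Bochner--Kodaira formula for $\db H_\varepsilon$ gives
\[
\|\db W_\varepsilon\|^2+\int|dp(W_\varepsilon)|_\chi^2\le\|\Box H_\varepsilon\|^2\le I.
\]
On the other hand,
\[
\int\langle dp(W_\varepsilon),\partial_l\rangle_\chi=\langle\db H_\varepsilon,\db H\rangle=\langle\Box H_\varepsilon,H\rangle\longrightarrow I .
\]
Expanding the square, we obtain
\begin{equation}\label{eq:equality}
\|\db W_\varepsilon\|^2+\int|dp(W_\varepsilon)-\partial_l|_\chi^2\longrightarrow0 .
\end{equation}
Since $\Box H_\varepsilon=-\dv_\mu W_\varepsilon+W_\varepsilon(\chi)$, it follows that $\dv_\mu W_\varepsilon\to0$ in $L^2_{\rm loc}$.

Over $B^\circ$, write $W_\varepsilon=W'_\varepsilon+\nabla H_\varepsilon$, with $W'_\varepsilon$ orthogonal to the fibers. By \eqref{eq:equality}, $W'_\varepsilon\to\partial'_l$ in $L^2_{\rm loc}$. Hence $\Box_pH_\varepsilon=\dv_\mu W'_\varepsilon-\dv_\mu W_\varepsilon$ tends to $\dv_\mu\partial'_l$ as a distribution. The operator $G$ acts continuously on distributions, and $\nabla H_\varepsilon=\nabla G\Box_pH_\varepsilon$. By \eqref{eq:lift}, we conclude that $W_\varepsilon\to\widehat\partial_l$ as a distribution over $B^\circ$.

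On a small coordinate ball around any point of $U$, solve $\db W''_\varepsilon=\db W_\varepsilon$ with $W''_\varepsilon\to0$ in $L^2$. The holomorphic fields $W_\varepsilon-W''_\varepsilon$ converge to $\widehat\partial_l$ locally uniformly outside a proper analytic subset. By the maximum principle, they converge on the whole ball. So $\widehat\partial_l$ is holomorphic and extends to a field $V_l$ on $U$.

The contraction of a holomorphic vector field with a K\"ahler form is $\db$-closed, hence $\db$-exact on rationally connected fibers. The uniqueness in \eqref{eq:lift} thus shows that $V_l=\widehat\partial_l$ for any K\"ahler form. It also shows that $[V_l,V_{l'}]=0$, since this is a holomorphic lift of $0$ with zero divergence.
\end{proof}

\section{Proofs}

Let $X$, $\sG$ and $h$ be as in Theorem \ref{thm:main}, and fix a K\"ahler form $\omega$ on $X$. The volume form defined by $h$ on the leaves is $\mu=e^{-f}\omega^r$, with $f\in C^\infty(X)$. A finite foliated atlas shows that every leaf has bounded geometry, and that the restriction of $f$ belongs to $\Cb$. Thus Theorem \ref{thm:liouville} applies to every leaf.

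We use the notation of Proposition \ref{prop:quotient}. Set $k=k(X,\sG)$ and $m=r-k$. Integration over the fibers gives a smooth volume form $\bar\mu=\phi_*\mu$ along the leaves of $\sE_{|Y^\circ}$. Fix a singular metric on $K_\sE$ with positive curvature current. It defines a singular volume form $\nu=e^b\,i^{m^2}\sigma\wedge\bar\sigma$ along the leaves, where $\sigma$ is a local generator of $K_\sE$ and the weight $b$ is psh. Define a function $u$ on $Y^\circ$ by
\[
\nu=e^u\bar\mu .
\]
Finally, the canonical projectors of the leaves form a smooth projector $\Pi$ of $\sG_{|X^\circ}$ onto $T_{X^\circ/Y^\circ}$.

\begin{prop}\label{prop:general}
With this notation, the following holds.
\begin{enumerate}
\item On every leaf of $\sE_{|Y^\circ}$, the function $u$ is constant, possibly $-\infty$, and $\Ric(\bar\mu)=0$.
\item If a leaf $L$ of $\sG$ meets $X^\circ$, then every point of $L$ lies on a free submanifold of dimension $k$.
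\end{enumerate}
\end{prop}

\begin{proof}
If $m=0$, the leaves that meet $X^\circ$ are fibers and there is nothing to prove. Assume that $m>0$.

\begin{claim}\label{claim:bounded}
The function $u$ is bounded above.
\end{claim}

\begin{proof}
By Proposition \ref{prop:quotient} (4), outside a subset of codimension at least two of $X$, the map $\phi$ is a morphism to the regular locus of $\sE$. There, $\phi^*\sigma$ is a local holomorphic section of $\wedge^m\sG^*$. The function $b\circ\phi+\log|\phi^*\sigma|_\omega^2$ does not depend on $\sigma$. It is $C\omega$-psh for some constant $C$. Hence it extends to $X$ and is bounded above. This gives $\phi^*\nu\wedge\omega^k\le C'\mu$ along the leaves. The fibers over $Y^\circ$ all have the same volume, so the claim follows by integration over the fibers.
\end{proof}

Recall Berndtsson's theorem \cite[Theorem 1.2]{berndtsson09}. If $p\colon U\to B$ is a proper submersion with $U$ K\"ahler, and $M$ is a semi-positive line bundle on $U$, then the $L^2$ metric on $p_*(K_{U/B}\otimes M)$ is semi-positive. We apply it over a plaque of $\sE_{|Y^\circ}$ with $M=-K_U$, and get $\Ric(\bar\mu)\ge0$. Along the leaves,
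\begin{equation}\label{eq:u}
dd^cu=dd^cb+\Ric(\bar\mu).
\end{equation}
Let $L$ be a leaf which meets $X^\circ$. Then $L^\circ=L\cap X^\circ$ is the complement of a proper analytic subset of $L$. On $L^\circ$, the function $u\circ\phi$ is either identically $-\infty$ or psh. In the second case we say that $L$ is \emph{good}. Almost every point of $X$ lies on a good leaf.

If $L$ is good, then $u\circ\phi$ extends to $L$ by Claim \ref{claim:bounded}. It is constant by Theorem \ref{thm:liouville}. So both terms on the right of \eqref{eq:u} vanish on $\phi(L^\circ)$. By continuity, $\Ric(\bar\mu)=0$ on every leaf of $\sE_{|Y^\circ}$. This proves (1).

It follows that $\bar\mu$ is the Lebesgue measure in suitable local coordinates on each leaf. By Proposition \ref{prop:criterion}, $\Pi$ is holomorphic along the leaves in $X^\circ$.

\begin{claim}\label{claim:extension}
There is an analytic subset $S\subset X$ of codimension at least two such that, for every good leaf $L$, the projector $\Pi_{|L^\circ}$ extends holomorphically to $L\setminus S$.
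\end{claim}

\begin{proof}
An invariant divisor contained in $X\setminus X^\circ$ meets no good leaf. So it suffices to treat a good leaf $L$ through a general point $x$ of a non-invariant prime divisor $D\subseteq X\setminus X^\circ$.

By Proposition \ref{prop:quotient} (4), $D$ dominates a prime divisor $D'\subseteq Y\setminus Y^\circ$. Since $x$ is general, $\beta$ is an isomorphism over $x$, the map $D\to D'$ is a submersion at $x$, and $\sE$ is regular at $y=\phi(x)$. The plaque of $\sG$ through $x$ is mapped into the plaque $B$ of $\sE$ through $y$. So $D'$ is not invariant, and by generality $B$ is transverse to $D'$. We take $B$ to be a small ball with $B\setminus Y^\circ=B\cap D'=\{t_1=0\}$.

By generic smoothness on the strata of $\psi^{-1}(D')$, the image of $d\psi$ contains $T_yD'$ at every point over $y$. Hence $\psi$ is transverse to $B$, and $\psi^{-1}(B)$ is a connected manifold of dimension $r$. Let $U$ be the complement in $\psi^{-1}(B)$ of the exceptional locus of $\beta$. The map $\beta$ identifies $U$ with an open neighborhood of $x$ in $L$.

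The function $b_{|B}$ is psh, and it is pluriharmonic outside $\{t_1=0\}$. So it is the sum of a pluriharmonic function and $\gamma\log|t_1|^2$, with $\gamma\ge0$. Since $u$ is constant, the density of $\bar\mu$ on $B$ is $|t_1|^{2\gamma}|H|^2$, with $H$ holomorphic and nowhere zero. On the other hand, in suitable coordinates at $x$, the map $U\to B$ is $(z_1^e,z_2,\dots,z_m)$ for some $e\ge1$. The density of $\bar\mu$ is therefore bounded away from zero near $y$. Thus $\gamma=0$.

After changing coordinates and shrinking $B$, we may assume that $B$ is the unit ball and that $\bar\mu$ is a multiple of the Lebesgue measure. The manifold $U$ is the complement of an analytic subset in a relatively compact weakly pseudoconvex K\"ahler domain. It has a complete K\"ahler metric by \cite[Th\'eor\`eme 1.5]{demailly82}. Proposition \ref{prop:criterion} now applies, and $\mathrm{Id}-\sum V_l\otimes dt_l$ is the required extension of $\Pi$.
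\end{proof}

In a foliated chart, almost every plaque lies in a good leaf and meets $S$ in codimension at least two. By Claim \ref{claim:extension} and Hartogs' theorem, $\Pi$ extends holomorphically to such a plaque. An arbitrary plaque which meets $X^\circ$ is a limit of such plaques. We identify them all with $\mathbb{D}^r$. Since $\Pi$ is continuous on $X^\circ$, the extensions converge locally uniformly outside a proper analytic subset of $\mathbb{D}^r$. By the maximum principle, they converge on $\mathbb{D}^r$.

So if $L$ is any leaf which meets $X^\circ$, then $\Pi$ extends to a holomorphic projector of $T_L$. Its image is a regular foliation $\sH_L$ of rank $k$ on $L$.

Let $x\in L$, and let $x_i\in L^\circ$ tend to $x$ in $L$. The fibers $F_i\subseteq L$ through the points $x_i$ have the same volume. By Lelong's lower bound for volumes and bounded geometry, they stay in a compact subset of $L$. A subsequence converges to a cycle, whose support $F\ni x$ is a connected compact analytic set of pure dimension $k$. It is a union of leaves of $\sH_L$, hence a single leaf. By Proposition \ref{prop:quotient} (3), $F$ is rationally connected. Its normal bundle in $L$ is flat, hence trivial. This proves (2).
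\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first show that every point of $X$ lies on a free submanifold of dimension $k$. The union of the leaves which do not meet $X^\circ$ is a proper invariant analytic subset, as one sees in foliated charts. Outside this subset, the assertion is Proposition \ref{prop:general} (2).

Now let $W$ be any irreducible invariant analytic subset. The pair $(\widetilde W,\widetilde\sG)$ of Subsection \ref{subsec:invariant} satisfies the hypothesis of the theorem. By Lemma \ref{lemma:dimension}, its quotient has fibers of dimension $k$. So the assertion holds on $W$ outside a proper invariant analytic subset. By noetherian induction, it holds everywhere.

By Lemma \ref{lemma:free}, $X$ is covered by open sets which are smoothly fibered in compact rationally connected manifolds of dimension $k$, tangent to $\sG$. By Proposition \ref{prop:quotient} (2), their very general fibers are fibers of $\phi$. These fibrations therefore glue to a smooth morphism onto a compact complex manifold. From now on, we denote this morphism by $\phi\colon X\to Y$. The form $\phi_*\omega^{k+1}$ is K\"ahler, and its class is rational if that of $\omega$ is. The foliation $\sG$ descends to a regular foliation $\sE$ on $Y$.

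Items (1) to (4) of Proposition \ref{prop:quotient} hold with $Z=X$ and $Y^\circ=Y$, and item (5) follows from them as before. So Proposition \ref{prop:general} applies with $Y^\circ=Y$.

Let $\theta$ be the curvature on $Y$ of the smooth metric on $K_\sE$ defined by $\bar\mu$. The current $T=\theta+dd^cu$ is positive. In foliated coordinates $(t,y)$, with $t$ along the leaves, $u$ depends only on $y$. Moreover, $\theta$ vanishes on the leaves. So the coefficients of $dt_l\wedge d\bar t_{l'}$ in $T$ vanish. By positivity, the mixed coefficients of $T$ vanish too, and these are the mixed coefficients of $\theta$. Thus $\sE$ lies in the kernel of $\theta$. Note also that the upper level sets of the Lelong numbers of $T$ are invariant. They are analytic by Siu's theorem.

We show that $K_\sE$ is nef. By P\u{a}un's criterion (\cite{paun98}, see also \cite[Section 3]{boucksom}), it suffices to check that it is pseudo-effective on every irreducible subvariety $\Gamma\subseteq Y$. Let $W$ be the smallest invariant analytic subset containing $\Gamma$. It is irreducible, and $\Gamma$ is not contained in its singular locus. By Lemma \ref{lemma:dimension} applied to $\phi^{-1}(W)$, the quotient of $X\times_Y\widetilde W$ is $\widetilde W$. The previous paragraph then gives a positive current in the pull-back of $c_1(K_\sE)$ to $\widetilde W$, whose Lelong upper level sets are invariant. By minimality of $W$, none of them contains the strict transform of $\Gamma$. Demailly's regularization theorem \cite{demailly92} shows that $K_\sE$ is pseudo-effective on $\Gamma$. This proves (1).

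Let $B$ be a leaf of $\sE$. Since $\Ric(\bar\mu)=0$ on $B$, Proposition \ref{prop:criterion} shows that the kernel of $\Pi$ is a flat holomorphic connection on $\phi^{-1}(B)\to B$. The fibers are compact, so this connection trivializes the family over $\widetilde B$. The equations $\dv_\mu V_l=0$ say that $\mu/\bar\mu$ is constant in this trivialization. This proves (2).

Finally, suppose that $h$ is semi-positive on $X$. Berndtsson's theorem, applied to $\phi$ and $M=-K_\sG$, shows that $-K_\sE$ is semi-positive. Since $K_\sE$ is nef, we get $K_\sE\equiv0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:positive}]
By Theorem \ref{thm:main} (2), the curvature of $h$ along the leaves has rank at most $k$ at every point. Hence $k=r$ and $\sG=T_{X/Y}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:flat}]
Suppose that $k>0$. Then every leaf contains rational curves. Moreover, $K_\sG$ restricts to $K_F$ on each fiber $F$ of $\phi$, so it is not pseudo-effective. Either assumption therefore forces $k=0$, and Theorem \ref{thm:main} gives the result.
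\end{proof}

\end{document}
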